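\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\amse}{\mathrm{AMSE}}
\newcommand{\afdp}{\mathrm{AFDP}}
\newcommand{\atpp}{\mathrm{ATPP}}

\title{Does better estimation mean better variable selection?\\
Exact asymptotics for nonconvex bridge estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

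\begin{abstract}
Two-stage variable selection thresholds an $\ell_q$-penalized least squares
(bridge) estimator. For Gaussian designs with $n/p\to\delta$ and $q\ge1$, Wang,
Weng and Maleki computed its asymptotic false discovery proportion (AFDP) and
true positive proportion (ATPP), and proved that a smaller mean square error
gives a better trade-off between the two. They left the range $0\le q<1$ open.
We characterize the global minimizer throughout this range, best subset
selection included, for every sampling ratio, positive noise level, tuning and
signal distribution. The Gaussian variable of the convex theory is replaced by
the endpoint of a diffusion, whose drift is fixed by an explicit min--max
problem. We prove that replica symmetry is always broken, in infinitely many
steps. The link between estimation and selection breaks as well: for every
$q<1$ and all small ATPP, the AFDP is strictly below the value that the convex
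theory assigns to the same mean square error. Finally, Ridge outperforms every
nonconvex bridge in large noise, while in small noise best subset selection
outperforms every convex bridge by an exponential factor.
\end{abstract}

\section{Introduction}

\subsection{Motivation and problem statement}
Suppose we observe $y=X\beta+w$ with $X\in\R^{n\times p}$ and wish to locate the
nonzero entries of $\beta$. A bridge estimator is a global minimizer
\begin{equation}\label{eq:bridge}
\hat\beta(q,\lambda)\in\arg\min_b L(b),\qquad
L(b)=\tfrac12\|y-Xb\|^2+\lambda\|b\|_q^q ,
\end{equation}
where $\|b\|_q^q=\sum_j|b_j|^q$ and $\|b\|_0^0$ counts the nonzero entries. The
associated two-stage variable selection method (TVS) reports
$\{j:|\hat\beta_j|\ge s\}$.

Wang, Weng and Maleki \cite{WWM} analyzed these methods for $q\ge1$ when $n$ and
$p$ are proportional. Their main result (Theorems 3.1 and 3.2 and Corollary 3.1
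there) is that, at a common ATPP, the estimator with the smaller asymptotic mean
square error (AMSE) has the smaller AFDP. They deduced that Ridge is the best
convex bridge in large noise and, under suitable conditions, that LASSO is the
best in small noise.

The penalties that promote sparsity most strongly have $q<1$. Section 6.1 of
\cite{WWM} poses the analysis of their global minimizers as an open problem. We
take up three questions:
\begin{quote}\em
What are the AMSE, AFDP and ATPP of a bridge estimator with $q<1$? Does the AMSE
still decide the quality of variable selection? Do Ridge and LASSO remain the
best choices once $q<1$ is allowed?
\end{quote}

\subsection{Our Contribution}
Theorem \ref{thm:main} answers the first question. It identifies the limit of
the minimum in \eqref{eq:bridge} and the limiting empirical laws of
$(\hat\beta,\beta)$. Its only assumptions are those of the convex theory, with
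positive noise. The answer is a minimum over a scalar $\tau$ of a strictly
concave maximum over a function $\kappa$. If several values of $\tau$ tie, the
theorem describes all limit points. Ties disappear after an arbitrarily small
random perturbation of the signal distribution (Proposition \ref{prop:unique}),
and all our other results hold whether or not they occur.

The convex theory corresponds to constant $\kappa$. Theorem \ref{thm:rsb} shows
that for $q<1$ the optimal $1/\kappa$ is never constant, nor even piecewise
linear. This changes the answer to the second question. Theorem \ref{thm:curve}
shows that the AFDP--ATPP formula of the convex theory fails for \emph{every}
$q<1$ and every model. Corollary \ref{cor:reverse} shows that the orderings by
AMSE and by AFDP can be opposite, even under optimal tuning. Theorems
\ref{thm:large} and \ref{thm:small} address the third question: Ridge keeps its
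place and LASSO does not.

\subsection{Related Work}
Exact asymptotics for convex penalties come from approximate message passing
\cite{BM,WMZ} or from Gaussian comparison \cite{TAH}. They have been applied to
variable selection in \cite{SBC,WWM,WSBBC,HW}, and \cite{CM} establishes limits
on what convex penalties can achieve.

For $q<1$ the available formulas rest on the replica method. The replica
symmetric prediction appears in \cite{RFG,ZMWWL}. Corrections with finitely many
steps of symmetry breaking, and the resulting non-Gaussian scalar noise, are
derived heuristically in \cite{BMS}. For multi-index models, \cite{MZ} states
conjectures with full symmetry breaking and proves algorithmic achievability
results. The closest rigorous work on global minimizers is \cite{VDRGK}. It
proves the replica symmetric formula for nonconvex problems that have Lipschitz
proximal maps and satisfy a stability condition. No bridge penalty with $q<1$ is
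covered, because its proximal map is discontinuous.

Free energy formulas were recently proved for Ising and spherical perceptrons
\cite{OAI,FS,CMo}, orthogonally invariant Ising models \cite{OAI}, the Hopfield
model \cite{ABCHIM}, and Gaussian vector spin glasses with bounded spins
\cite{CHI}. These are close relatives of the first assertion of Theorem
\ref{thm:main}, although we do not use them. Variable selection requires in
addition the law of the exact minimizer, for unbounded coordinates and a
singular penalty.

Our proof adapts Guerra's interpolation \cite{Gue}, carried out one row at a time
as in cavity arguments for the perceptron \cite{Tal}, and the
Aizenman--Sims--Starr scheme \cite{ASS}. It relies on Panchenko's ultrametricity
and synchronization theorems \cite{Pan,PanMS}. Synchronizing a system with an
auxiliary cascade is an idea of Mourrat \cite{Mou21}, as is the passage from the
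control representation of \cite{AC,JT} to martingales \cite{Mou23}. Two features
specific to least squares let us complete the argument: the inequality
\eqref{eq:key}, and a parametrization in which the functional is strictly
concave.

\section{Our Asymptotic Framework and Some Preliminaries}

\subsection{Asymptotic framework}
We use the setting of \cite{BM,WWM}.

\begin{definition}\label{def}
The vectors $\beta,w$ are deterministic and, as $p\to\infty$:
(a) $n/p\to\delta\in(0,\infty)$;
(b) the empirical law of $\beta$ converges in the Wasserstein distance $W_2$ to
$p_B=(1-\epsilon)\delta_0+\epsilon p_G$, where $0<\epsilon<1$ and $p_G(\{0\})=0$,
and the fraction of zero entries tends to $1-\epsilon$;
(c) $\|w\|^2/n\to\sigma^2>0$;
(d) the entries of $X$ are independent $N(0,1/n)$.
\end{definition}

Throughout, $B\sim p_B$, $G\sim p_G$ and $Z\sim N(0,1)$ are independent, and
$\Phi,\phi$ are the normal distribution function and density. AMSE is the limit
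of $\|\hat\beta-\beta\|^2/p$. AFDP is the limiting fraction of selected variables
that are null. ATPP is the limiting fraction of non-null variables that are
selected. The proximal map is
$\eta_q(x;\chi)=\arg\min_b\{\frac12(x-b)^2+\chi|b|^q\}$.

\subsection{The convex case}
For $q\ge1$ the empirical law of $(\hat\beta,\beta)$ converges to the law of
$(\eta_q(B+\tau Z;\chi),B)$ for some $\chi$, where $\tau^2=\sigma^2+\amse/\delta$.
At any attainable ATPP level $\zeta\in(0,1)$ the AFDP is therefore
\begin{equation}\label{eq:gauss}
F_\tau(\zeta)=\frac{(1-\epsilon)\PP(\tau|Z|>z)}{(1-\epsilon)\PP(\tau|Z|>z)+\epsilon\zeta},
\qquad\text{where }\PP(|G+\tau Z|>z)=\zeta .
\end{equation}
This is continuous and strictly increasing in $\tau$, which is the main result of
\cite{WWM}. The tuning $\lambda_q^*$ that minimizes the AMSE gives
\begin{equation}\label{eq:opt}
\tau^2=\sigma^2+R_q(\tau)/\delta,\qquad
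R_q(\tau)=\inf_{\chi>0}\E\big(\eta_q(B+\tau Z;\chi)-B\big)^2 ;
\end{equation}
see \cite[Theorem B.1 and Lemma B.1]{WWM}.

\subsection{A scalar model for the nonconvex case}
From now on $q\in[0,1)$ unless stated otherwise. Let $\cK$ be the set of functions
$\kappa:[0,1]\to(0,\infty)$ such that $1/\kappa$ is continuous, nonincreasing and
concave. Write $\kappa_t=\kappa(t)$ and $m=-(1/\kappa)'$. The function $m$ is
nonnegative, nondecreasing and integrable. For $\tau>0$ and $\kappa\in\cK$, let $V$
solve
\begin{equation}\label{eq:pde}
V_t+\frac{\tau^2}2V_{xx}-\frac{m(t)}2V_x^2=0,\qquad
V(1,x)=\min_b\Big\{\frac{\kappa_1}2(x-b)^2+\lambda|b|^q\Big\}.
\end{equation}
With a Brownian motion $W$ independent of $B$, define
\begin{equation}\label{eq:sde}
x_0=B,\qquad dx_t=\tau\,dW_t-m(t)V_x(t,x_t)\,dt,\qquad
\hat B=\eta_q(x_1;\lambda/\kappa_1),
\end{equation}
and let $\nu_{\tau,\kappa}$ be the law of $(\hat B,B)$. Appendix \ref{app:scalar}
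shows that these objects are well defined. Finally set
\begin{gather}
\cP(\tau,\kappa)=\frac{\sigma^2\kappa_0}2
+\frac{\tau^2}2\int_0^1\kappa_t\Big(1-\frac1\delta-\kappa_t\Big)dt
+\frac1\delta\E V(0,B),\notag\\
\cE=\inf_{\tau\ge\sigma}\ \sup_{\kappa\in\cK}\ \cP(\tau,\kappa),\label{eq:minmax}
\end{gather}
and let $\cT$ be the set of $\tau$ that attain the infimum.

\section{Our Main Contribution}

\subsection{What does a nonconvex bridge estimator converge to?}

\begin{theorem}\label{thm:main}
Let $q\in[0,1)$ and $\lambda>0$.
\begin{itemize}
\item[(i)] Almost surely $n^{-1}\min_bL(b)\to\cE$. The set $\cT$ is nonempty. For
each $\tau\in\cT$ the supremum in \eqref{eq:minmax} is attained at exactly one
$\kappa$. We call such a pair $(\tau,\kappa)$ a \emph{state}.
\item[(ii)] Every state satisfies $\kappa\le1$, $m=0$ on $[0,\sigma^2/\tau^2)$, and
\[
\tau^2=\sigma^2+\delta^{-1}\E(\hat B-B)^2 .
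\]
\item[(iii)] Almost surely, for any choice of global minimizers, the empirical laws
of $(\hat\beta,\beta)$ are relatively compact in $W_2$, and each limit point is
$\nu_{\tau,\kappa}$ for a state $(\tau,\kappa)$. Along the corresponding
subsequence, for every $s>0$,
\begin{equation}\label{eq:formulas}
\begin{gathered}
\amse=\E(\hat B-B)^2,\\
\atpp=\PP\big(|\hat B|\ge s\mid B\ne0\big),\qquad
\afdp=\PP\big(B=0\mid|\hat B|\ge s\big).
\end{gathered}
\end{equation}
\end{itemize}
\end{theorem}

The proof is in Appendix \ref{app:main}. We use \eqref{eq:formulas} to define the
AMSE, ATPP and AFDP of any state. When the state is unique, the whole sequence
converges. This is the typical situation, in the following sense.

\begin{proposition}\label{prop:unique}
Fix $\gamma\in(0,1)$ and replace $p_G$ by
$(1-\sum_{i\ge1}a_i)p_G+\sum_{i\ge1}a_i\delta_i$, where the $a_i$ are independent and
uniform on $[0,\gamma2^{-i}]$. For almost every $(a_i)$ there is exactly one state.
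\end{proposition}

If $\kappa$ is constant, then $m=0$ and $x_1=B+\tau W_1$. Restricting
\eqref{eq:minmax} to constants thus gives the replica symmetric formula. A step
function $m$ corresponds to finitely many steps of symmetry breaking. Neither is
ever optimal.

\begin{theorem}\label{thm:rsb}
For every $q\in[0,1)$, $\lambda>0$ and every state, $m(t)\to\infty$ as $t\to1$.
Moreover, restricting \eqref{eq:minmax} to constant $\kappa$ gives a value strictly
smaller than $\cE$.
\end{theorem}

Both statements are proved in Appendix \ref{app:rsb}. The analogue of Theorem
\ref{thm:rsb} for the Sherrington--Kirkpatrick model is due to \cite{ACZ}.

\subsection{Does the AMSE still rank variable selection schemes?}

By Theorem \ref{thm:main}(ii), the relation $\tau^2=\sigma^2+\amse/\delta$ survives
the loss of convexity. If the AMSE still determined the trade-off, the AFDP would
be $F_\tau(\zeta)$.

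\begin{theorem}\label{thm:curve}
For every $q\in[0,1)$, $\lambda>0$ and every state $(\tau,\kappa)$, there is
$\zeta_0>0$ such that each {\rm ATPP} level $\zeta\in(0,\zeta_0)$ is attained by a
threshold $s$, and at this threshold
\[
\afdp<F_\tau(\zeta).
\]
\end{theorem}

Hence, in any model, \eqref{eq:gauss} describes the TVS with exponent
$q\in[0,\infty)$ if and only if $q\ge1$. The next result shows that
\cite[Corollary 3.1]{WWM}, which compares optimally tuned estimators, becomes false
when $q<1$ is admitted.

\begin{corollary}\label{cor:reverse}
There are a model as in Definition \ref{def}, an exponent $q\in(0,1)$ and $c>0$
with the following property. Take any $\lambda$ and any state whose {\rm AMSE} is
within $c$ of the infimum over all tunings and states. Then, for some
$q'\in(2,4)$, the estimator $\hat\beta(q',\lambda^*_{q'})$ has strictly smaller
{\rm AMSE} and, at some common {\rm ATPP} level, strictly larger {\rm AFDP}.
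\end{corollary}

The proofs are in Appendix \ref{app:curve}.

\begin{remark}
The drift in \eqref{eq:sde} points toward the origin and weakens far from it. A
null coordinate that reaches a high threshold spends more time where the drift is
strong than a non-null one does. False discoveries are therefore suppressed more
than true ones, and the AMSE does not record this.
\end{remark}

\subsection{The best bridge estimator for variable selection}

In view of Corollary \ref{cor:reverse}, comparisons involving $q<1$ have to be made
on the AFDP itself.

\subsubsection{Large noise}

\begin{theorem}\label{thm:large}
Fix $\delta$, $p_B$, $q\in[0,1)$ and $\zeta\in(0,1)$. If $\sigma$ is large enough,
then for every $\lambda>0$, every state and every threshold with $\atpp=\zeta$, the
{\rm AFDP} is strictly larger than that of optimally tuned two-stage Ridge at level
$\zeta$.
\end{theorem}

The large noise optimality of Ridge, proved in \cite{WWM} against each $q\ge1$,
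thus holds against each $q\ge0$.

\subsubsection{Small noise}
Let $M_1(\epsilon)=\min_\chi\{(1-\epsilon)\E\eta_1^2(Z;\chi)+\epsilon(1+\chi^2)\}$ be
the phase transition of LASSO. Note that $M_1(\epsilon)>\epsilon$.

\begin{theorem}\label{thm:small}
Suppose $\delta>\epsilon$ and $|G|$ is bounded away from $0$ and $\infty$. Fix an
{\rm ATPP} level $\zeta\in(0,1)$ for which $|G|$ has a unique $(1-\zeta)$-quantile
$g$. Let $\sigma\to0$. For $q=0$, $\lambda=\sigma$ and any choice of states,
\[
\frac{\amse}{\sigma^2}\to\frac{\delta\epsilon}{\delta-\epsilon},\qquad
\limsup\sigma^2\log\afdp\le-\frac{g^2}2\Big(1-\frac\epsilon\delta\Big).
\]
For each $q\ge1$ with optimal tuning,
$\liminf\sigma^2\log\afdp\ge-\frac{g^2}2\big(1-M_1(\epsilon)/\delta\big)_+$.
\end{theorem}

The limit of the AMSE is that of least squares on the true support. Both theorems
are proved in Appendix \ref{app:best}.

\section{Discussion}

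\subsection{Uniqueness of the state}
We prove uniqueness of $\kappa$ given $\tau$, but uniqueness of $\tau$ only in the
generic sense of Proposition \ref{prop:unique}. We do not expect it to hold for all
parameters, since an accurate and an inaccurate fit may have the same cost. Whether
it holds for almost every $\lambda$ in a fixed model is left open.

\subsection{Scope}
Our results concern global minimizers and independent Gaussian designs. They do not
say what a polynomial-time algorithm can reach. Theorem \ref{thm:small} compares
$q=0$ with $q\ge1$ and does not rank the exponents in $(0,1)$.

\section{Conclusion}
For $q<1$, a bridge estimator behaves like a proximal map applied to the endpoint of
the diffusion \eqref{eq:sde}. The drift of this diffusion never vanishes
identically. As a result, the equivalence between estimation and variable selection
holds exactly for the convex bridges. Ridge still wins in large noise, whereas in
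small noise best subset selection beats all convex choices.

\newpage
\appendix
\begin{center}\textbf{\large Supplementary material}\end{center}

\section{Organization}
Appendix \ref{app:prelim} studies the scalar problem and states the spin glass
results that we use. Appendix \ref{app:main} proves Theorem \ref{thm:main}.
Appendices \ref{app:rsb}--\ref{app:best} prove the remaining statements in the order
in which they appear.

\section{Preliminaries}\label{app:prelim}

\subsection{Some notation and reductions}\label{app:red}
Constants $c,C>0$ may change from line to line. For $b\in\R^p$, let $\nu_b$ be the
empirical law of $(b,\beta)$ and $\tau(b)^2=\sigma^2+\|b-\beta\|^2/n$.

With $u=b-\beta$ the loss is $\frac12\|w-Xu\|^2$. Outside an event of exponentially
small probability, $\|X\|_{\rm op}\le C$. On a ball of radius $O(\sqrt n)$, moving $u$
by $\iota\sqrt n$ therefore changes the loss by $O(\iota n)$. Consider the infimum of
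the loss plus a deterministic function over a deterministic subset of such a ball.
By Gaussian concentration and Borel--Cantelli, it is almost surely within $o(n)$ of
its mean. By rotation invariance, the mean changes by $o(n)$ if $w$ is replaced by an
independent $N(0,\sigma^2I)$ vector. In Lemmas \ref{lem:low} and \ref{lem:up} we take
$w$ to be such a vector.

For each $c>0$ there is $c'>0$ such that, almost surely for large $p$,
\begin{equation}\label{eq:rsv}
\|Xv\|\ge c'\|v\|\quad\text{whenever }v\in\operatorname{span}(\beta,e_j:j\in I),\ 
|I|\le(1-c)n .
\end{equation}
Indeed, there are at most $2^p$ subspaces, and each unit sphere has an $\iota$-net of
size $(3/\iota)^{(1-c)n+1}$. A unit vector satisfies $\|Xv\|\le C\iota$ with
probability at most $(C'\iota)^n$. Take $\iota$ small.

\subsection{The scalar problem}\label{app:scalar}
The map $\eta_q(\cdot;\chi)$ is odd and vanishes on an interval $(-z_0,z_0)$. At $z_0$
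it jumps to $(2\chi(1-q))^{1/(2-q)}$, and beyond $z_0$ it is continuous and strictly
increasing. Also $V_x(1,x)=\kappa_1(x-\eta_q(x;\lambda/\kappa_1))$ is bounded and has
the sign of $x$.

If $m$ is a step function, \eqref{eq:pde} is solved by the Cole--Hopf transform: on
each step $e^{-mV/\tau^2}$, or $V$ itself if $m=0$, solves the backward heat
equation. Gaussian smoothing preserves Lipschitz bounds on the logarithm, symmetric
unimodality and log-convexity. Apply the last property to
$e^{-m(V-\kappa x^2/2)/\tau^2}$. We find that $V(t,\cdot)$ is even and
\begin{equation}\label{eq:V}
|V_x|\le C,\qquad V_{xx}\le\kappa_t,\qquad 0\le V_x(t,x)/x\le\kappa_t .
\end{equation}
The maximum principle gives $\|V^m-V^{m'}\|_\infty\le C\|m-m'\|_{L^1}$. This defines $V$
for all $m$ and preserves \eqref{eq:V}. By Duhamel's formula, the higher
$x$-derivatives are bounded on $[0,t_1]$ for each $t_1<1$; compare \cite{JT}. So
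\eqref{eq:sde} has a unique pathwise solution, and $|x_t-B-\tau W_t|\le C$.

Write $W_t=tZ+\omega_t$, where $\omega$ is a Brownian bridge. Since
$V_{xx}\le\kappa_t$ and $\int m\kappa=\log(\kappa_1/\kappa_0)$, the endpoint $x_1$ is,
given $(B,\omega)$, an increasing function of $Z$ with slope at least
$\tau\kappa_0/\kappa_1$. Thus $x_1$ has a bounded density, uniformly in $B$. By
It\^o's formula, $V_x(t,x_t)$ is a bounded martingale. By semiconcavity it converges
to $V_x(1,x_1)$.

Below, filtrations are generated by an initial $\sigma$-field, for which $B$ is
measurable, and by independent Brownian motions that include $W$. For a square
integrable martingale $U$, with $U$ and $W$ in $\R^d$, put
\begin{align*}
\Gamma(\tau,\kappa,U)&=\frac{\kappa_0}2\E|U_0|^2+\frac12\int_0^1\kappa_t\,d\E|U_t|^2
-\tau\,\E\Big[U_1\cdot\int_0^1\kappa\,dW\Big],\\
A(\tau,\kappa)&=\frac{\sigma^2\kappa_0}2+\frac{\tau^2}2\int_0^1\kappa(1-\kappa)\,dt .
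\end{align*}
The functional $\Gamma$ is locally Lipschitz in $\tau$, in $\kappa$ for the supremum
norm, and in $U_1\in L^2$. For $d=1$ define
\begin{align}
\cP(\tau,\kappa,U)&=A(\tau,\kappa)+\delta^{-1}\big(\Gamma(\tau,\kappa,U)+\lambda\E|B+U_1|^q\big)\notag\\
&=\frac{\kappa_0}2\Big(\sigma^2+\frac{\E U_0^2}\delta\Big)
+\frac{\tau^2}2\int\kappa\Big(1-\frac1\delta-\kappa\Big)dt\notag\\
&\qquad+\frac1{2\delta}\int\kappa\,d\E(U_t-\tau W_t)^2+\frac\lambda\delta\E|B+U_1|^q .
\label{eq:PU}
\end{align}

\begin{lemma}\label{lem:verif}
We have $\cP(\tau,\kappa)=\min_U\cP(\tau,\kappa,U)$, and the minimizer $U^*$ has
$U_1^*=\hat B-B$. If $\cP(\tau,\kappa,U)-\cP(\tau,\kappa)\to0$, then
$\E(U_1-U_1^*)^2\to0$, uniformly over the law of $B$ and the filtration. Moreover,
$\|U_1^*\|_{L^2}\le2\|B\|_{L^2}+\tau$.
\end{lemma}

\begin{proof}
Define the martingale $Y_t=-\kappa_0U_0+\int_0^t\kappa\,(\tau\,dW-dU)$ and the process
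$\tilde x=B+U+Y/\kappa$. Then $\tilde x_0=B$ and $d\tilde x=\tau\,dW-mY\,dt$.
Integration by parts gives
\[
\Gamma+\frac{\tau^2}2\int\kappa
=\frac{\E Y_0^2}{2\kappa_0}+\int\frac{d\E Y_t^2}{2\kappa_t}
=\frac{\E Y_1^2}{2\kappa_1}+\frac12\int m\,\E Y_t^2\,dt .
\]
By It\^o's formula for $V(t,\tilde x_t)$, the gap
$\delta(\cP(\tau,\kappa,U)-\cP(\tau,\kappa))$ equals
\[
\frac12\E\int m\,(Y_t-V_x(t,\tilde x_t))^2dt
+\E\Big[\frac{\kappa_1}2(\tilde x_1-B-U_1)^2+\lambda|B+U_1|^q-V(1,\tilde x_1)\Big].
\]
Both terms are nonnegative. Both vanish for $U_t^*=x_t-B-V_x(t,x_t)/\kappa_t$, which is
a martingale with $Y_t=V_x(t,x_t)$ and $\tilde x=x$.

Suppose the gap tends to zero. Gronwall's inequality on $[0,t_1]$ gives
\[
|\tilde x_1-x_1|\le C(t_1)\int_0^1m\,|Y_t-V_x(t,\tilde x_t)|\,dt+C\int_{t_1}^1m\,dt ,
\]
so $\tilde x_1-x_1\to0$ in $L^2$. Away from $\pm z_0$ the minimizer in \eqref{eq:pde}
is uniformly well separated, and $x_1$ has a bounded density. The second term then
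forces $U_1-U_1^*\to0$ in probability. Its integrand is at least
$\frac{\kappa_1}4(\tilde x_1-B-U_1)^2-C$, which supplies uniform integrability.

Finally $|\hat B|\le|x_1|$, and $\E x_1^2\le\E B^2+\tau^2$ because the drift points
toward zero.
\end{proof}

Let $\cK_R=\{\kappa\in\cK:\kappa\le R\}$. This set is convex, because a weighted
harmonic mean of positive concave functions is concave. Concavity of $1/\kappa$ also
gives
\begin{equation}\label{eq:K}
\kappa_t\le\kappa_0/(1-t),\qquad m(t)\kappa_t\le1/(1-t).
\end{equation}

\begin{lemma}\label{lem:saddle}
The function $\cP(\tau,\cdot)$ has a maximizer $\kappa^*$ on $\cK_R$. Its martingale
$U^*$ satisfies
\begin{equation}\label{eq:saddle}
\cP(\tau,\kappa,U^*)\le\cP(\tau,\kappa^*)-\tfrac{\tau^2}2\|\kappa-\kappa^*\|_{L^2}^2
\qquad(\kappa\in\cK_R).
\end{equation}
\end{lemma}

\begin{proof}
For constants $\kappa\downarrow0$ we have
$\cP(\tau,\kappa)/\kappa\to\frac12(\sigma^2+\tau^2+\E B^2/\delta)$, so the supremum is
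positive. If $\kappa_0\to0$ in $\cK_R$, then \eqref{eq:K} and the choice $U=-B$ give
$\limsup\cP\le0$. A maximizing sequence therefore has a subsequence that converges
pointwise on $[0,1)$ to some $\kappa^*\in\cK_R$. Let $U^*$ be the martingale of
$\kappa^*$. Along the subsequence, $\cP(\tau,\kappa)\le\cP(\tau,\kappa,U^*)\to
\cP(\tau,\kappa^*)$ by \eqref{eq:PU}. So $\kappa^*$ is a maximizer.

Let $U^h$ be the martingale of $(1-h)\kappa^*+h\kappa$. Since \eqref{eq:PU} is concave
in $\kappa$,
\[
\cP(\tau,\kappa^*)\ge(1-h)\cP(\tau,\kappa^*,U^h)+h\,\cP(\tau,\kappa,U^h).
\]
Hence $\cP(\tau,\kappa,U^h)\le\cP(\tau,\kappa^*)$. The $U^h$ are bounded in $L^2$, so the
same display and Lemma \ref{lem:verif} give $U^h\to U^*$ as $h\to0$. Thus $\kappa^*$
maximizes $\cP(\tau,\cdot,U^*)$. This function is affine minus
$\frac{\tau^2}2\|\kappa\|_{L^2}^2$, which gives \eqref{eq:saddle}.
\end{proof}

\subsection{Results from spin glass theory}
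Let $\mu$ be the distribution function of a law on $[0,1]$ whose support is finite
and contains $1$. The Ruelle cascade with parameter $\mu$ is a random probability
$(v_\alpha)$ on the leaves of a tree. It carries an ultrametric overlap
$t_{\alpha\alpha'}$ with $t_{\alpha\alpha}=1$, and the overlap of two samples has law
$\mu$. Let $W^\alpha$ be Brownian motions in $\R^d$ that agree up to time
$t_{\alpha\alpha'}$ and move independently afterwards, and put
$h^\alpha=\int_0^1a(t)\,dW_t^\alpha$. Gibbs averages are written $\langle\cdot\rangle$.

\begin{itemize}
\item[(F1)] \cite[Chapters 2 and 4]{Pan}, \cite[Chapter 14]{Tal}. For $f$ Lipschitz or
concave quadratic, $\E\log\sum_\alpha v_\alpha e^{f(h^\alpha)}=\Psi(0,0)$, where
\[
\Psi_t+\tfrac12a^2(\Delta\Psi+\mu|\nabla\Psi|^2)=0,\qquad\Psi(1,\cdot)=f .
\]
In particular, for a scalar Gaussian field $z$ with covariance
$c(t_{\alpha\alpha'})$, we have $\E\log\sum v_\alpha e^{z_\alpha}=\frac12\int\mu\,dc$.
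Reweighting by $e^f$, or by such a function of several tree-indexed Gaussian fields,
does not change the law of the overlaps. After reweighting, and given the overlaps,
the sampled paths are copies of $dh=a^2\mu\nabla\Psi\,dt+a\,dW$ that branch at the
overlap times. The logarithm of the sum differs from its conditional mean, given the
variables shared by all leaves, by an amount whose $L^1$ norm is bounded in terms of
$\mu$.

\item[(F2)] \cite[Chapters 2 and 3]{Pan}, \cite{PanMS}; see \cite{Mou21} for systems
coupled to a cascade. Consider Gibbs measures on countable sets carrying positive
semidefinite kernels $Q,Q'$ with unit diagonal. Add to the exponent the perturbation
$n^{1/3}\sum_{k+l\ge1}2^{-k-l}\pi_{kl}g_{kl}$. Here the $g_{kl}$ are independent Gaussian
fields with covariances $Q^kQ'^{\,l}$, and the $\pi_{kl}$ are independent and uniform on
$[1,2]$. Assume the log partition function has $L^1$ fluctuations $O(\sqrt n)$,
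uniformly over fixed $\pi_{kl}\in[0,3]$. Then, for $\pi$ in sets of probability tending
to one, every subsequential limit of the arrays $(Q,Q')$ of independent samples
satisfies the Ghirlanda--Guerra identities. Consequently $\bar Q=(Q+Q')/2$ is a limit
in law of cascade overlap arrays, and $Q=a(\bar Q)$, $Q'=a'(\bar Q)$ for nondecreasing
Lipschitz maps $a,a'$ of $[0,1]$ onto itself.

\item[(F3)] \cite[Section 1.3]{Pan}. Let $g$ be a field that, given the Gibbs measure,
is centered Gaussian with bounded covariance. For $f$ a sum of functions as in (F1),
$\E\log\langle e^{f(g)}\rangle$ is a continuous functional of the law of the covariance
array of the samples. So are the moments of $g$ and of the overlaps under the
reweighted measure.
\end{itemize}

The perturbation in (F2) changes the expected log partition function by $O(n^{2/3})$.
In our applications the fluctuation bound follows from (F1) and the Gaussian
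Poincar\'e inequality, since all configurations have norm $O(\sqrt n)$.

For a finite set $S\subset\{u\in\R^d:|u|^2=\varrho\}$ and $J:S\to\R$, define
\[
\Gamma_S(\tau,\kappa)=\inf\{\Gamma(\tau,\kappa,U)+\E J(U_1):U_1\in S\}.
\]
If $m=\theta\tau^2\mu$ on $[0,1)$ and $h^\alpha=\tau\int\kappa\,dW^\alpha$, then
\begin{equation}\label{eq:uninv}
\frac1\theta\E\log\sum_\alpha v_\alpha\exp\Big(\theta\max_{u\in S}\{h^\alpha\cdot u-J(u)\}\Big)
=\frac{\kappa_1\varrho}2-\Gamma_S(\tau,\kappa).
\end{equation}
Indeed, $\theta\mu\tau^2\kappa^2dt=d\kappa$. The control representation \cite{AC,JT} of
the equation in (F1) writes the left side as
\[
\sup_{\varphi}\ \E\Big[\max_{u\in S}\Big\{u\cdot\Big(\tau\!\int\!\kappa\,dW+\int\!\varphi\,d\kappa\Big)-J(u)\Big\}
-\frac12\int|\varphi|^2d\kappa\Big]
\]
over adapted $\varphi$. Write the maximum as a supremum over random variables
$U_1\in S$ and exchange the two suprema. The optimal control is $\varphi_t=U_t$, and an
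integration by parts gives \eqref{eq:uninv}.

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

\subsection{Roadmap of the proof}
We bound the minimum of the loss over finite subsets of a sphere, from below by
interpolation and from above by a cavity computation. Discretization transfers both
bounds to $L$. The stability statement of Lemma \ref{lem:verif} then identifies the
law of the minimizer.

\subsection{The lower bound}

\begin{lemma}\label{lem:low}
Fix $\tau>\sigma$ and $\kappa\in\cK$, and put $\varrho=\tau^2-\sigma^2$. Let
$S\subset\{u\in\R^p:\|u\|^2=n\varrho\}$ with $\log|S|\le Cn$, and let $J:S\to\R$. Then
\[
\E\min_{u\in S}\big\{\tfrac12\|w-Xu\|^2+J(u)\big\}\ge nA(\tau,\kappa)+\Gamma_S(\tau,\kappa)-o(n).
\]
\end{lemma}

\begin{proof}
By uniform approximation we may assume that $m$ is a step function. Take $\theta$ so
large that $\mu=m/(\theta\tau^2)<1$ on $[0,1)$, and put $\mu(1)=1$. Let
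$h^\alpha=\tau\int\kappa\,dW^\alpha\in\R^p$ and $r(u)=w-Xu$. For $0\le j\le n$ define
\[
F_j=\frac1\theta\E\log\sum_{u,\alpha}v_\alpha\exp\Big(
-\frac\theta2\sum_{i\le j}r_i(u)^2-\theta J(u)+\theta\sqrt{1-j/n}\;h^\alpha\cdot u+\text{pert}\Big).
\]
The perturbation is that of (F2), with $Q=u\cdot u'/(n\varrho)$ and
$Q'=t_{\alpha\alpha'}$. The expected minimum is at least $-F_n-o(n)$. By
\eqref{eq:uninv}, $F_0\le n\kappa_1\varrho/2-\Gamma_S+Cn/\theta+o(n)$. Since $\theta$ is
arbitrarily large, it suffices to prove
\begin{equation}\label{eq:incr}
\limsup_n\max_j\,(F_{j+1}-F_j)\le-A(\tau,\kappa)-\kappa_1\varrho/2 .
\end{equation}

\emph{Step 1: the limit of an increment.}
Let $\langle\cdot\rangle$ be the Gibbs average with $j$ rows and field coefficient
$\sqrt{1-(j+1)/n}$. With an independent copy $\tilde h$ of $h$,
\[
\theta(F_{j+1}-F_j)=\E\log\big\langle e^{-\theta r_{j+1}(u)^2/2}\big\rangle
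-\E\log\big\langle e^{\theta\tilde h^\alpha\cdot u/\sqrt n}\big\rangle .
\]
The right side is bounded uniformly in $j$ and $\pi$. We can therefore choose $j$,
$\pi$ and a subsequence along which (F2) applies and the increment converges to at
least the left side of \eqref{eq:incr}.

Let $\xi$ be the distribution function of $\bar Q_{12}$. For $z\in[0,1]$ set
\[
v(z)=\sigma^2+\varrho a(z),\quad c(z)=\tau^2\!\int_0^{a'(z)}\!\!\kappa^2dt,\quad
k(z)=\kappa(a'(z)),\quad D(z)=1+\theta\!\int_z^1\!\xi\,dv .
\]
By (F1), $Q'_{12}$ has law $\mu$. So $\xi=\mu\circ a'$ outside the flat pieces of $a'$,
and $dk=\theta\xi\,dc$. Note also that $\int dc/k^2=\tau^2$.

The new row has covariance $v$. The corresponding equation in (F1) is solved by
\begin{equation}\label{eq:row}
\Psi(z,r)=-\frac\theta2\Big(\frac{r^2}{D(z)}+\int_z^1\frac{dv}D\Big).
\end{equation}
The second field has covariance $(v-\sigma^2)c$, and integration by parts gives
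\[
\theta\int\xi\,d\big((v-\sigma^2)c\big)=\int(D-1)\,dc+\kappa_1\varrho-\int k\,dv .
\]
By (F1) and (F3), $-2$ times the increment converges to
\[
\frac{\sigma^2}{D(0)}+\int\Big(\frac1D-k\Big)dv+\int(D-1)\,dc+\kappa_1\varrho .
\]
Since $2A=\sigma^2\kappa_0+\int(1/k-1)\,dc$, it remains to show
\begin{equation}\label{eq:key}
\frac{\sigma^2}{D(0)}+\int\Big(\frac1D-k\Big)dv+\int D\,dc\ \ge\ \sigma^2\kappa_0+\int\frac{dc}k .
\end{equation}

\emph{Step 2: proof of \eqref{eq:key}.}
Put $e=1/D(0)-\kappa_0$, $\tilde k=k+e>0$ and $f=D\tilde k$. Then $f(0)=1$ and
$d\log f=\theta\xi\,(dc/\tilde k-dv/D)$. Define $I(0)=0$ and
\[
dI=(1/D-\tilde k)\,dv+(D-1/\tilde k)\,dc=(f-1)(dc/\tilde k-dv/D).
\]
The function $\Omega=f-1-\log f$ is nonnegative, and $d\Omega=\theta\xi\,dI$. As $1/\xi$ is
nonincreasing, integration by parts gives $I(1)-I(z)\ge-\Omega(z)/(\theta\xi(z))$
whenever $\xi(z)>0$.

Let $z_*=\inf\{\xi>0\}$. On $[0,z_*]$ we have $f=1$ and $I=0$. For $z>z_*$ we have
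$\Omega(z)\le C\xi(z)^2(z-z_*)^2$. Letting $z\downarrow z_*$ gives $I(1)\ge0$. Hence the
left side of \eqref{eq:key} is at least
\[
\sigma^2\kappa_0+e\tau^2+\int\frac{dc}{k+e}
=\sigma^2\kappa_0+\int\Big(\frac e{k^2}+\frac1{k+e}\Big)dc\ge\sigma^2\kappa_0+\int\frac{dc}k .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:low}
Fix $\tau\ge\sigma$, $\kappa\in\cK$ and $\gamma>0$. There is $\iota>0$ such that, almost
surely for large $p$, every $b$ with $|\tau(b)-\tau|\le\iota$ satisfies
$L(b)/n\ge\cP(\tau,\kappa)-\gamma$. If also $W_2(\nu_b,\nu_{\tau,\kappa})\ge\gamma$, then
$L(b)/n\ge\cP(\tau,\kappa)+\iota$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be either of the two sets of vectors $b$. Take an $\iota\sqrt n$-net of
the sphere $\|u\|^2=n((\tau+\iota)^2-\sigma^2)$. Assign each $b\in\mathcal B$ to the net
point nearest to $b-\beta$, which is at distance $O(\sqrt{\iota n})$. Let $S$ be the set
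of points used. Let $J(u)$ be the infimum of $\lambda\|b\|_q^q$ over the $b$ assigned to
$u$. Apply Lemma \ref{lem:low} and undo the rounding on both sides:
\begin{align*}
\frac1n\E\inf_{\mathcal B}L\ge{}& A(\tau,\kappa)
+\frac1n\inf_{\beta+U_1\in\mathcal B}\big\{\Gamma(\tau,\kappa,U)+\lambda\E\|\beta+U_1\|_q^q\big\}\\
&-O(\sqrt\iota)-o(1).
\end{align*}
The expression in braces is a sum over coordinates. Apply Lemma \ref{lem:verif} to a
uniformly chosen coordinate. Since $V(0,\cdot)$ is Lipschitz, the first line of the
right side equals $\cP(\tau,\kappa)+o(1)$ plus a nonnegative gap. This proves the first
claim.

If the gap is small, then so is $p^{-1}\E\|U_1-U_1^*\|^2$, where the coordinates of
$U^*$ are the independent optimal martingales started from the $\beta_j$. These
satisfy $|U^*_{1,j}|\le C+\tau|W_{1,j}|$, and their laws depend continuously on
$\beta_j$. By the law of large numbers, $\nu_{\beta+U_1^*}\to\nu_{\tau,\kappa}$ in $W_2$.
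For the second set $\mathcal B$, the gap is thus bounded below independently of
$\iota$. Take $\iota$ small.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:up}
Fix integers $N,K$, $\tau>\sigma$ and $\gamma>0$, and put $\varrho=\tau^2-\sigma^2$. Let
$S\subset\{u\in\R^N:|u|^2=K\varrho\}$ be finite, and extend $J:S\to\R$ additively to
$S^\ell$. Let $(n,p)=(K\ell,N\ell)$. There is $\kappa\in\cK_1$, constant on
$[0,\sigma^2/\tau^2]$, such that
\[
\limsup_{\ell\to\infty}\frac1n\E\min_{u\in S^\ell}\big\{\tfrac12\|w-Xu\|^2+J(u)\big\}
\le A(\tau,\kappa)+\frac1K\Gamma_S(\tau,\kappa)+\gamma .
\]
\end{lemma}

\begin{proof}
Choose $\theta$ with $\log|S|/(K\theta)\le\gamma/2$, and let
\[
F_\ell=\frac1\theta\E\log\sum_{u\in S^\ell}\exp\Big(-\frac\theta2\|w-Xu\|^2-\theta J(u)+\text{pert}\Big),
\]
with $Q=Q'=u\cdot u'/(n\varrho)$ in (F2). The left side of the claim is at most
$\gamma/2-K^{-1}\liminf(F_{\ell+1}-F_\ell)$.

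\emph{Step 1: adding a block.}
Let $X'$ be an $n\times p$ matrix with independent $N(0,1/(n+K))$ entries. Let
$\langle\cdot\rangle$ be the perturbed Gibbs average on $S^\ell$ with residual
$r(u)=w-X'u$. System $\ell$ has design $X'+X''$, where the entries of $X''$ have
variance $K/(n(n+K))$. Its loss is
\[
\tfrac12\|r\|^2-z(u)+\tfrac12\|X''u\|^2,\qquad z(u)=r(u)\cdot X''u .
\]
System $\ell+1$ has $N$ more columns $\tilde X$ and $K$ more rows. At $(u,\tilde u)$ its
loss is
\[
\tfrac12\|r\|^2-h(u)\cdot\tilde u+\tfrac12\|\tilde X\tilde u\|^2+\tfrac12|g(u)+O(n^{-1/2})|^2,
\qquad h(u)=\tilde X^Tr(u),
\]
where $g(u)\in\R^K$ holds the residuals of $u$ in the new rows.

Both $\|X''u\|^2$ and $\|\tilde X\tilde u\|^2$ converge to $K\varrho$ in
$L^2(\E\langle\cdot\rangle)$, so they cancel. Such replacements are allowed inside
$\E\log\langle\cdot\rangle$: the averages are bounded in $L^2$, and their logarithms are
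bounded below in $L^2$ by Jensen's inequality. The covariances of the two
perturbations differ by $O(n^{-1/3})$. Therefore
\begin{equation}\label{eq:ass}
\theta(F_{\ell+1}-F_\ell)=\E\log\Big\langle e^{-\theta|g|^2/2}\sum_{\tilde u\in S}
e^{\theta(h\cdot\tilde u-J(\tilde u))}\Big\rangle-\E\log\langle e^{\theta z}\rangle+o(1).
\end{equation}
For two samples, put $t_{12}=(\sigma^2+u^1\cdot u^2/n)/\tau^2$ and
$C_{12}=r(u^1)\cdot r(u^2)/n$. Up to $o(1)$, each coordinate of $g$ has covariance
$\tau^2t_{12}$, each coordinate of $h$ has covariance $C_{12}$, and $z$ has covariance
$K(\tau^2t_{12}-\sigma^2)C_{12}$. Outside a negligible event, $C_{12}$ is uniformly bounded.

\emph{Step 2: the residual overlap.}
Let $\langle\cdot\rangle_-$ be $\langle\cdot\rangle$ with the first two rows removed. Choose
$\pi$ and a subsequence along which (F2) applies to $\langle\cdot\rangle_-$ and the right
side of \eqref{eq:ass} converges to at most $\theta\liminf(F_{\ell+1}-F_\ell)$. Let $\mu$
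be the limiting distribution function of $t_{12}$. It vanishes below $\sigma^2/\tau^2$.
Define
\[
1/\kappa_t=1+\theta\tau^2\int_t^1\mu,\qquad c(t)=\tau^2\int_0^t\kappa^2 .
\]
By (F1) and (F3), restoring the two rows does not change the limiting overlap array.
For a cascade, (F1) and \eqref{eq:row} show that the two restored rows are independent
given the overlaps, and that each follows $dr=-m\kappa r\,dt+\tau\,dW$. Since
$d(\kappa r)=\tau\kappa\,dW$ and $\kappa_1=1$, the endpoint is $\tau\int\kappa\,dW$. So
$\E[r_i(u^1)r_i(u^2)\mid t_{12}]=c(t_{12})$ for $i=1,2$. By exchangeability of the rows
and (F3),
\[
\E\big\langle(C_{12}-c(t_{12}))^2\big\rangle
=\E\Big\langle\prod_{i=1}^2\big(r_i(u^1)r_i(u^2)-c(t_{12})\big)\Big\rangle+O(1/n)\to0 .
\]
The moments of $r_i$ needed here are bounded, because the weight $e^{-\theta r_i^2/2}$
can only lower them. In the same way, $C_{11}\to c(1)$.

\emph{Step 3: evaluation.}
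All covariances in \eqref{eq:ass} are now functions of $t_{12}$. By (F3) we may replace
$\mu$, with arbitrarily small error, by a cascade parameter that vanishes below
$\sigma^2/\tau^2$. We update $\kappa$ and $c$ accordingly. Independent fields contribute
additively in (F1). After division by $\theta$, the field $g$ contributes
$-\frac{K\tau^2}2\int\kappa$ by \eqref{eq:row}. The field $h$ contributes at least
$K\kappa_1\varrho/2-\Gamma_S$ by \eqref{eq:uninv}. The subtracted term is
\[
\frac{K\theta}2\int\mu\,d\big((\tau^2t-\sigma^2)c\big)
=\frac K2\Big(\tau^2\!\int\!\kappa(1-\kappa)+\kappa_1\varrho+\sigma^2\kappa_0-\tau^2\!\int\!\kappa\Big).
\]
The total is at least $-KA(\tau,\kappa)-\Gamma_S(\tau,\kappa)$.
\end{proof}

\begin{proposition}\label{prop:up}
Let $U$ be a martingale for the filtration of $(B,W)$, with
$\tau_U^2:=\sigma^2+\E U_1^2/\delta>\sigma^2$. Let $\tau\ge\sigma$ and $\gamma>0$. There are
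$\kappa\in\cK$ and a real number $e<\kappa_0$ with
\begin{equation}\label{eq:e}
\kappa\le\max(1,\tau_U/\tau),\qquad \tau_U^2=\tau^2\int_0^1\frac{\kappa^2}{(\kappa-e)^2}\,dt,
\end{equation}
such that, almost surely for large $p$, some $b$ with $|\tau(b)-\tau_U|\le\gamma$ satisfies
\[
L(b)/n\le\cP(\tau,\kappa,U)-e^2\tau_U^2/(2\kappa_1)+\gamma .
\]
If $\tau=\tau_U$, then $\kappa$ is constant on $[0,\sigma^2/\tau^2]$.
\end{proposition}

\begin{proof}
\emph{Step 1: discretization.}
Fix a small $\iota$, then a large $N$, and put $K=\lceil\delta N\rceil+1$. Choose
$\beta^0\in\R^N$ whose empirical law tends to $p_B$ in $W_2$ as $N\to\infty$. Let $S$ be an
$\iota\sqrt N$-net of the sphere $|u|^2=K(\tau_U^2-\sigma^2)$, and let
\[
J(u)=\min\{\lambda\|b\|_q^q:\ |b-\beta^0-u|\le2\iota\sqrt N\}.
\]
Let $\kappa'\in\cK_1$ be given by Lemma \ref{lem:up} at $\tau_U$, with error $\iota$.

Put $\ell=\lfloor p/N\rfloor$, so that $n\le K\ell\le n(1+O(1/N))$ for large $p$. After a
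permutation, $\beta$ is within $\iota\sqrt p$ of $\ell$ copies of $\beta^0$ padded with zeros.
Take the minimizer $u\in S^\ell$ in Lemma \ref{lem:up}, and form $b$ from the vectors
that attain $J$ in each block. Then $\|b-\beta-u\|\le3\iota\sqrt p$. Discarding the
surplus rows lowers the loss, and rescaling the design costs $O(n/N)$. Thus
\[
L(b)/n\le A(\tau_U,\kappa')+\Gamma_S(\tau_U,\kappa')/K+O(\iota).
\]
Let $U'$ be any martingale such that $(B,U_1')$ has the law of $(B,U_1)$. Take $N$
independent copies, order them so that their values of $B$ are ranked like $\beta^0$,
and round the vector of endpoints to $S$. The law of large numbers gives
$\Gamma_S/N\le\Gamma(\tau_U,\kappa',U')+\lambda\E|B+U_1|^q+O(\iota)$. The size of $N$ needed
depends only on $\iota$ and the law of $(B,U_1)$, because $\kappa'\le1$. Hence, for all
such $U'$,
\begin{equation}\label{eq:allU}
L(b)/n\le\cP(\tau_U,\kappa',U')+O(\iota).
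\end{equation}

\emph{Step 2: a change of time.}
Use the clock $c=\tau_U^2\int_0^t\kappa'^2$, and write $k(c)$ for $\kappa'$ in this clock.
Then $k$ is convex, nondecreasing and Lipschitz, and $\int dc/k^2=\tau_U^2$. There is
therefore a unique $e>-k(0)$ with $\int dc/(k+e)^2=\tau^2$. Introduce a new time by
$dt=dc/(\tau^2(k+e)^2)$, and let $\kappa$ be $k+e$ in this time. Since
$-(1/\kappa)'=\tau^2\,dk/dc$, we have $\kappa\in\cK$. If $e>0$, then $k+e\ge(1+e)k$, so
$1+e\le\tau_U/\tau$. This proves \eqref{eq:e}. If $\tau=\tau_U$, then $\kappa=\kappa'$.

In the clock $c$, the process $\tau\int\kappa\,dW$ is a standard Brownian motion.
Transport it, together with $U$, to the time of $\kappa'$. This gives a martingale $U'$
with $U_1'=U_1$ and $\Gamma(\tau,\kappa,U)=\Gamma(\tau_U,\kappa',U')+\frac e2\E U_1^2$. Using
$2A(\tau_U,\kappa')=\sigma^2k(0)+\int(1/k-1)\,dc$ and its analogue for $k+e$, we get
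\[
2\big(\cP(\tau,\kappa,U)-\cP(\tau_U,\kappa',U')\big)
=e\tau_U^2+\int\Big(\frac1{k+e}-\frac1k\Big)dc
=\int\frac{e^2\,dc}{k^2(k+e)}\ge\frac{e^2\tau_U^2}{\kappa_1}.
\]
Combine this with \eqref{eq:allU}.
\end{proof}

\subsection{Completing the proof}

\emph{Step 1: upper bound on the minimum.}
By Lemma \ref{lem:verif}, there is $R_0\ge1$ such that $\tau_{U^*}\le R_0\tau$ for all
$\tau\ge\sigma$ and all $\kappa$. Apply Proposition \ref{prop:up} to the martingale of
Lemma \ref{lem:saddle} with $R=R_0$. By \eqref{eq:saddle},
\begin{equation}\label{eq:ub}
\limsup n^{-1}\min L\le\max_{\cK_{R_0}}\cP(\tau,\cdot)\qquad\text{for every }\tau\ge\sigma .
\end{equation}
In particular, the left side is at most $\cE$.

\emph{Step 2: $\tau(\hat\beta)\le C$ for large $p$.}
From $L(\hat\beta)\le L(0)$ we get $\|X\hat\beta\|^2\le Cn$ and $\|\hat\beta\|_q^q\le Cn$. If
$q>0$, all entries except the $n/2$ largest are bounded, and \eqref{eq:rsv} applies to
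the rest. If $q=0$ and $\delta>1$, then \eqref{eq:rsv} applies directly.

If $q=0$ and $\delta\le1$, it suffices to show $\cE<\lambda$, since then $\hat\beta$ has at
most $(1-c)n$ nonzero entries. Let $\varphi$ be smooth, odd and compactly supported, with
$\varphi(x)=x$ on $[-1,1]$. Let $I$ be an independent Bernoulli$(\delta)$ variable known at
time $0$. Take $B+U_1=I(\tau W_1-\varphi(\tau W_1))$. For large $\tau$, \eqref{eq:PU} gives
\[
\cP(\tau,\kappa,U)\le C\kappa_0+\frac{\tau^2}2\int\kappa(f-\kappa)\,dt+\lambda\Big(1-\frac c\tau\Big),
\quad f(t)=\E\big(\E[\varphi'(\tau W_1)\mid W_t]\big)^2 .
\]
Here $f\le f(1)\le C/\tau$ and $\int f=\tau^{-2}\E\varphi(\tau W_1)^2\le C/\tau^3$. So
$\|f\|_{L^2}\le C/\tau^2$. Since $\kappa_0\le\|\kappa\|_{L^2}$, the supremum over $\kappa$ is at
most $\lambda-c\lambda/\tau+C/\tau^2<\lambda$.

\emph{Step 3: part (i).}
Cover $[\sigma,C]$ by finitely many of the neighborhoods in Proposition \ref{prop:low},
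choosing for each $\tau$ a $\kappa$ with $\cP(\tau,\kappa)>\cE-\gamma$. This gives
$\liminf n^{-1}\min L\ge\cE$. If $\cT\cap[\sigma,C]$ were empty, the same argument would
give a strict inequality, contradicting Step 1. For $\tau\in\cT$, \eqref{eq:ub} now
shows that the maximum over $\cK_{R_0}$ equals $\cE$. The maximizer $\kappa^\tau$ is thus
optimal in every $\cK_R$ with $R\ge R_0$. So \eqref{eq:saddle} holds on all of $\cK$, and
$\kappa^\tau$ is unique. Write $U^\tau$ for its martingale.

\emph{Step 4: part (ii).}
Apply Proposition \ref{prop:up} to $U=U^\tau$ and let $\gamma\to0$. Since
$n^{-1}\min L\to\cE$, inequality \eqref{eq:saddle} forces $e\to0$ and
$\kappa\to\kappa^\tau$ in $L^2$. By \eqref{eq:K}, $\kappa_0$ stays away from zero. So
\eqref{eq:e} gives $\tau_U=\tau$. The approximating functions are then at most $1$ and
constant on $[0,\sigma^2/\tau^2]$, and so is $\kappa^\tau$. We have also shown that
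\begin{equation}\label{eq:near}
\text{for each state there are $b$ with }L(b)\le\min L+o(n)\text{ and }\tau(b)\to\tau .
\end{equation}

\emph{Step 5: part (iii).}
Repeat the covering argument. For $\tau\in\cT$ use $\kappa^\tau$ and the second claim of
Proposition \ref{prop:low}. For $\tau\notin\cT$ use a $\kappa$ with
$\cP(\tau,\kappa)>\cE$. We conclude that the $W_2$ distance from $\nu_{\hat\beta}$ to the set
$\{\nu_{\tau,\kappa^\tau}:\tau\in\cT\cap[\sigma,C]\}$ tends to zero.

This set is compact. Indeed, $\cT$ is closed because $\sup_\kappa\cP$ is lower
semicontinuous. If $\tau_j\to\tau$ in $\cT$, then $\cP(\tau_j,\kappa^\tau,U^{\tau_j})\le\cE$ by
\eqref{eq:saddle}, so $U^{\tau_j}\to U^\tau$ by Lemma \ref{lem:verif}. Finally, $|\hat B|$
has no atom in $(0,\infty)$, and the fraction of null coordinates tends to $\PP(B=0)$.
So \eqref{eq:formulas} follows from the portmanteau theorem. \qed

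\section{Proof of Proposition \ref{prop:unique} and Theorem \ref{thm:rsb}}\label{app:rsb}

\subsection{Proof of Proposition \ref{prop:unique}}
The bound on $\tau$ in Step 2 above and the constant $R_0$ are uniform in $a=(a_i)$. Also
$0\le V(0,x)\le\lambda\E|x+\tau Z|^q$. So $\cE$ is Lipschitz in each $a_i$, and for almost
every $a$ all its partial derivatives exist. Fix such an $a$ and a state
$(\tau,\kappa^\tau)$.

Change $a_i$ by $h$, keeping $U^\tau$ as the same function of $(B,W)$. This adds
$h\,l(\kappa)$ to \eqref{eq:PU}, where $l$ is bounded and $L^2$-continuous on $\cK_{R_0}$. By
\eqref{eq:ub} and \eqref{eq:saddle}, the new value of $\cE$ is at most
$\cE+h\,l(\kappa^\tau)+o(h)$. Hence
\[
\partial\cE/\partial a_i=l(\kappa^\tau)=\frac\epsilon\delta\Big(V(0,i)-\int V(0,x)\,p_G(dx)\Big).
\]
All states therefore have the same sequence $V(0,i)$, up to an additive constant. We
show that this sequence determines $\tau$.

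For $q=0$, the two-sided bound \eqref{eq:V0} below, with the scale $\tau$ restored,
gives $\lambda-V(0,x)=\exp(-x^2/(2\tau^2)+O(x))$.

For $q>0$, let $\bar V(t,x)=\min_b\{\frac{\kappa_t}2(x-b)^2+\lambda|b|^q\}$. For large $x$ it
solves $\bar V_t=\frac m2\bar V_x^2$. So $V-\bar V$ solves a linear backward equation with
drift $-\frac m2(V_x+\bar V_x)$, source $\frac{\tau^2}2\bar V_{xx}$ and zero terminal value.
The Feynman--Kac formula, stopped on leaving $(x/2,2x)$, gives
\[
V(0,x)-\bar V(0,x)\sim\tfrac12\tau^2\lambda q(q-1)x^{q-2}.
\]
Also $\lambda x^q-\bar V(0,x)\sim(\lambda q)^2x^{2q-2}/(2\kappa_0)$. The sequence thus
determines first $\kappa_0$, hence $\bar V(0,\cdot)$, and then $\tau$. \qed

\subsection{Proof of Theorem \ref{thm:rsb}}
Let $Y_t=V_x(t,x_t)$, so that $d\E Y_t^2=\kappa_t^2\,d\E(U_t^*-\tau W_t)^2$. For $t_1<1$ and
small $h>0$, replacing $1/\kappa$ by $1/\kappa-h(t-t_1)_+$ keeps us in $\cK$. Differentiate
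\eqref{eq:PU} at $h=0$ and use \eqref{eq:saddle}:
\[
\int_{t_1}^1\E(Y_1-Y_t)^2dt=\int_{t_1}^1(t-t_1)\,d\E Y_t^2\le C(1-t_1)^2 .
\]
By monotonicity, $\E(Y_1-Y_t)^2\le C(1-t)$ for $t$ near $1$.

Suppose $m$ is bounded. Then the drift in \eqref{eq:sde} is bounded. By Girsanov's
theorem and H\"older's inequality, $\PP(|x_t-z_0|\le\sqrt{1-t})\ge c(1-t)^{3/4}$. From such
a position, $x_1$ lands within $O(\sqrt{1-t})$ of $z_0$ on each side with probability at
least $c$. Since $V_x(1,\cdot)$ jumps at $z_0$, we get
$\E(Y_1-Y_t)^2\ge c(1-t)^{3/4}$, a contradiction.

In particular, $\kappa$ is at positive $L^2$ distance from the constants. The last claim
follows from \eqref{eq:saddle}. \qed

\section{Proof of Theorem \ref{thm:curve} and Corollary \ref{cor:reverse}}\label{app:curve}

\subsection{Roadmap of the proof}
Rescaling $x$, $G$ and $\lambda$, we may assume $\tau=1$. By Theorems \ref{thm:main}(ii)
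and \ref{thm:rsb}, $t_0=\inf\{m>0\}$ lies in $(0,1)$. Write $\PP_b$ for the law of the
diffusion started from $b\in\R$. A large threshold corresponds to a test $\{|x_1|>z\}$
with $z$ large. Its power is the ATPP, which decreases continuously to zero. It
suffices to show that, for large $z$, this power exceeds the power of the test based
on $|B+Z|$ that has the same size.

\subsection{The case $0<q<1$}
Let $g(x)=\lambda qx^{q-1}$. We claim that, uniformly in $t$,
\begin{equation}\label{eq:Vx}
V_x(t,x)=g(x)+O(x^{2q-3})\qquad(x\to\infty).
\end{equation}
At $t=1$ this follows from $V_x=g(\eta_q)$ and $\eta_q=x-O(x^{q-1})$. In general,
$V_x(t,x)=\E[V_x(1,x_1)\mid x_t=x]$, and the path leaves $[x/2,2x]$ with probability at
most $e^{-cx^2}$. This first gives $V_x=O(x^{q-1})$. Hence
$x_1=x+W_1-W_t+O(x^{q-1})$ outside that event. A Taylor expansion of $g$ gives
\eqref{eq:Vx}.

Let $0\le b\le3z$ and $W_t=tZ+\omega_t$. Given $\omega$, we have $x_1>z$ if and only if
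$Z>Z^*$, where $Z^*=z-b+\int mV_x(t,x_t)\,dt$ along the path that ends at $z$. Put
$\bar x_t=tz+(1-t)b$. On the event $\|\omega\|_\infty\le t_0z/4$, this path satisfies
$x_t=\bar x_t+\omega_t+O(z^{q-1})$. So, by \eqref{eq:Vx},
\begin{gather*}
Z^*=z_b+\int m\,g'(\bar x_t)\,\omega_t\,dt+O\big(z^{2q-3}(1+\|\omega\|_\infty^2)\big),\\
z_b=z-b+\int m\,g(\bar x_t)\,dt .
\end{gather*}
The middle term is odd in $\omega$ and of size $O(z^{q-2}\|\omega\|_\infty)$. The difference
$D=Z^*-z_b$ is bounded for all $\omega$.

If $z_b\ge0$, then $\Phi(-Z^*)=\Phi(-z_b)\exp(-hD+O(D^2))$ with
$h=\phi(z_b)/\Phi(-z_b)\asymp1+z_b=O(z)$. Take expectations. The odd term cancels to
first order, and the excluded event contributes at most $e^{Cz-cz^2}$. We obtain
$\E\Phi(-Z^*)=\Phi(-z_b)(1+O(hz^{2q-3}))$. If $z_b<0$, the same argument applies to
$\Phi(Z^*)$. In both cases,
\[
\PP_b(x_1>z)=\Phi\big(-z_b+O(z^{2q-3})\big),\qquad0\le b\le3z .
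\]
In particular, the size of our test is $2\Phi(-z')$, where $z'$ is within $O(z^{2q-3})$ of
the value of $z_b$ at $b=0$. The Gaussian test of this size has power
$\E[\Phi(|G|-z')+\Phi(-|G|-z')]$.

Choose $b_0>0$ with $\PP(2b_0\le|G|\le3b_0)>0$. For $b\ge b_0$ we have
$\int m\,(g(tz)-g(\bar x_t))\,dt\ge cz^{q-2}$. Since $q-2>2q-3$,
\[
\PP_b(x_1>z)\ge\Phi(b-z'+cz^{q-2}),\qquad b_0\le b\le3z .
\]
The gain in power from this range is at least $cz^{q-2}\phi(z'-2b_0)$. The possible losses
come from $|G|<b_0$, from the term $\Phi(-|G|-z')$, and from $|G|>3z$. They total at most
$2\Phi(b_0-z')+\Phi(C-2z)$, which is of smaller order.

\subsection{The case $q=0$}
Let $H(t,x)=\PP(|x+W_1-W_t|>z)$. By It\^o's formula,
\begin{equation}\label{eq:d}
d(b):=H(0,b)-\PP_b(|x_1|>z)=\int_{t_0}^1m(t)\,\E_b[V_xH_x(t,x_t)]\,dt .
\end{equation}
The product $V_xH_x$ is nonnegative. We show that $d(b)/d(0)$ is much smaller than the
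Gaussian likelihood ratio at $z$.

Here $V(1,x)=\lambda$ for $|x|>z_0$, and the total drift is bounded. We have
$V_x(t,x)=\E[V_x(1,x_1)\mid x_t=x]$ and, by It\^o's formula,
$\E[V(1,x_1)\mid x_t=x]\le V(t,x)\le\E V(1,x+W_{1-t})$. Therefore
\begin{equation}\label{eq:V0}
|V_x(t,x)|\le Ce^{-\frac{(|x|-C)_+^2}{2(1-t)}},\qquad
\lambda-V(t,x)=e^{-\frac{x^2}{2(1-t)}+O(1+|x|)},
\end{equation}
the second estimate being uniform on $[0,t_1]$ for any $t_1<1$. Also
$|H_x|\le(1-t)^{-1/2}e^{-(z-|x|)^2/(2(1-t))}$. Since $x_t=b+W_t+O(1)$, a Gaussian integral
gives, for $t_0\le t\le t_1$ and $b\ge0$,
\begin{equation}\label{eq:ldp}
\E_b[V_xH_x]\le\exp\Big(-\frac{z^2}{2(1-t^2)}+\frac{b(z-b)}{1+t}+O(z+b)\Big).
\end{equation}

For $b=0$ the reverse inequality also holds. Given the Brownian bridge on $[0,t]$, the
variable $x_t$ is an increasing Lipschitz function of $W_t$ that differs from $W_t$ by
$O(1)$. Its density is thus at least $e^{-x^2/(2t)-O(1+|x|)}$. Integrate over
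$[x_*,x_*+C']$, where $x_*=tz/(1+t)$. If $C'$ is large, \eqref{eq:V0} shows that the
integral of $V_x$ over this interval is at least $\frac12(\lambda-V(t,x_*))$. The exponents
of the density, of this integral and of $H_x$ add up to $-z^2/(2(1-t^2))-O(z)$.

Times $t>t_1$ contribute at most $e^{-z^2/(5(1-t_1))}$ to \eqref{eq:d}. This is $o(d(0))$
if $t_1$ is close to $1$. Hence
\[
\frac{d(b)}{d(0)}\le o(1)+\max_{t_0\le t\le1}\exp\Big(\frac{b(z-b)}{1+t}+O(z+b)\Big).
\]
Fix $a\in(1/(1+t_0),1)$. For large $z$ this gives $d(b)\le d(0)$ when $b\ge3z/2$, and
\begin{equation}\label{eq:ratio}
d(b)\le d(0)\,e^{a(bz-b^2/2)}
\end{equation}
when $\sqrt z\le b\le3z/2$. Since $x_{t_0}=b+W_{t_0}$, the function $e^{b^2/(2t_0)}d(b)$ is
the Laplace transform of a positive measure, so it is log-convex. Interpolating between
$0$ and $\sqrt z$ extends \eqref{eq:ratio} to $0\le b\le\sqrt z$.

The power of the Gaussian test is a concave function of its size. At size $2\Phi(-z)$ its
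slope is $\Lambda=\E[e^{-G^2/2}\cosh(Gz)]$, which tends to infinity. Lowering the size by
$d(0)$ thus costs the Gaussian test at least $\Lambda d(0)$ in power. By \eqref{eq:ratio} and
Jensen's inequality, our test loses only
\[
\E\,d(|G|)\le d(0)\big(1+(2\Lambda)^a\big)<\Lambda d(0).
\]
This completes the proof of Theorem \ref{thm:curve}. \qed

\subsection{Proof of Corollary \ref{cor:reverse}}
Take $\delta=2$, and let $A_q$ be the infimum of the AMSE for the exponent $q$. For $q\ge1$,
$\sqrt{R_q}$ is $1$-Lipschitz in $\tau$ and in $p_B$ (for $W_2$), and it is continuous in
$q\in[2,4]$. So \eqref{eq:opt} is the fixed point equation of a contraction in $\tau$. Thus
$A_q$ is continuous in $p_B$ and in $q\in[2,4]$. Also $\tau^2\le2\sigma^2$.

First let $B\sim N(0,1)$ and $Y=B+\tau Z$. Then
\[
R_q(\tau)=\frac{\tau^2}{1+\tau^2}+\inf_\chi\E\Big(Y-\eta_q(Y;\chi)-\frac{\tau^2Y}{1+\tau^2}\Big)^2 .
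\]
As $\chi\to0$, $(Y-\eta_q(Y;\chi))/\chi\to q|Y|^{q-1}\operatorname{sgn}Y$ in $L^2$. So, as
$\tau\to0$, the infimum is $\tau^4(1-C_q+o(1))$ with $C_q=(\E|Z|^q)^2/\E|Z|^{2q-2}$. We have
$C_2=1>C_1=2/\pi>C_4=3/5$. Hence $A_2<A_1<A_4$ for a small fixed $\sigma$. This persists
for $p_B=(1-\epsilon)\delta_0+\epsilon N(0,1)$ with $\epsilon$ close to $1$.

Next, $A_q\to A_1$ as $q\uparrow1$. The LASSO objective is strongly convex because $\delta>1$,
and $\big||x|^q-|x|\big|\le o(1)(1+x^2)$. By \eqref{eq:near}, the AMSE of every state
therefore converges to that of LASSO, uniformly over $\lambda\le\lambda_0$. For
$\lambda>\lambda_0$ we have $\E|\hat B|^q\le C/\lambda_0$. The AMSE is then at least
$\E B^2-o(1)\ge A_1-o(1)$ as $\lambda_0\to\infty$, uniformly in $q\in[1/2,1)$.

Fix $q<1$ and $c>0$ with $A_2<A_q<A_q+c<A_4$. Given a state as in the corollary, choose
$\zeta$ from Theorem \ref{thm:curve}. By continuity, some $q'\in(2,4)$ has $A_{q'}$ smaller
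than, and arbitrarily close to, the AMSE of the state. Its AFDP is then arbitrarily close
to $F_\tau(\zeta)$, which exceeds the AFDP of the state. \qed

\section{Proof of Theorems \ref{thm:large} and \ref{thm:small}}\label{app:best}

\subsection{Proof of Theorem \ref{thm:large}}
Consider any sequence $\sigma\to\infty$ of tunings, states and thresholds with
$\atpp=\zeta$. It suffices to show that Ridge wins along a subsequence.

First, $\tau^2\ge(1+c)\sigma^2$ for some $c>0$. Otherwise $\E\hat B^2=o(\sigma^2)$ along a
subsequence. Nonzero values of $\hat B$ have probability at least $\epsilon\zeta$. Since
$\kappa_1\le1$, their magnitude is at least $(2\lambda(1-q))^{1/(2-q)}$. So
$\lambda=o(\sigma^{2-q})$. Evaluating $L$ at $hX^Tw$ for a small fixed $h$ gives
$\cE\le(\frac12-c')\sigma^2$. But \eqref{eq:saddle} gives
$\cE\ge\cP(\tau,1,U^*)\ge(\frac12-o(1))\sigma^2$, a contradiction.

Put $t_1=\sigma^2/\tau^2$, so that $x_{t_1}=B+\sigma Z$ in law. Let
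$\psi(v)=\PP(|\hat B|\ge s\mid x_{t_1}=\sigma v)$, an even function. By \eqref{eq:V} and
\eqref{eq:K}, for $0\le h\le c/2$ the process $x_{t_1(1+h)}/\sigma$ is a Brownian motion with
drift at most $2/c$ times its absolute value. By Girsanov's theorem and Pinsker's
inequality, its law at time $h$ is within $C(1+|v|)\sqrt h$ of $N(v,h)$ in total variation.
Thus
\[
|\psi(v)-\psi(v')|\le C(1+|v|+|v'|)\sqrt h+|v-v'|/\sqrt h .
\]
Along a subsequence, $\psi$ converges locally uniformly to a continuous function
$\psi_\infty$.

The power is $\zeta=\E\psi(Z+G/\sigma)$ and the size is $\E\psi(Z)$. A second order expansion
gives
\[
\zeta-\E\psi(Z)=\frac{\E G^2}{2\sigma^2}\Big(\E[\psi_\infty(Z)(Z^2-1)]+o(1)\Big).
\]
Optimally tuned Ridge has $\tau/\sigma\to1$. It satisfies the same expansion with
$\psi_\infty$ replaced by $\psi_0=\mathbf 1\{|v|>z_\zeta\}$, where
$\E\psi_0(Z)=\zeta=\E\psi_\infty(Z)$. Finally,
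\[
\E[(\psi_0-\psi_\infty)(Z)(Z^2-1)]=\E[(\psi_0-\psi_\infty)(Z)(Z^2-z_\zeta^2)]>0,
\]
because the last integrand is nonnegative and $\psi_\infty$ is continuous. So Ridge has the
smaller size, and hence the smaller AFDP. \qed

\subsection{Proof of Theorem \ref{thm:small}}
Let $q=0$ and $\lambda=\sigma$. Take $b$ as in \eqref{eq:near} and put $u=b-\beta$. Let $I$ and
$\hat I$ be the supports of $\beta$ and $b$, and let $k=|I\setminus\hat I|$. We omit terms that
are $o(n)$.

From $L(b)\le L(\beta)$ we get $|\hat I|\le|I|+\sigma n$ and
$\frac12\|Xu\|^2\le\|w\|\|Xu\|+\sigma k$. Since $\delta>\epsilon$, \eqref{eq:rsv} applies for small
$\sigma$. Since $|G|$ is bounded below, $k\le C\|u\|^2\le C\|Xu\|^2$. It follows that
$k\le C\sigma^2n$.

Let $b'$ be the least squares fit on $I'=I\cup\hat I$. From $L(b)\le L(b')$ we get
$\frac12\|X(b-b')\|^2\le\sigma k$, so $\|b-b'\|^2\le C\sigma^3n$. For a fixed set $I'\supset I$ of
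size $j\le(1-c)n$, the ratio $\|b'-\beta\|^2/(\sigma^2n)$ concentrates exponentially at
$j/(n-j)$. Indeed, for Gaussian $w$ it is distributed as $\chi^2_j/\chi^2_{n-j+1}$, and rotation
invariance covers deterministic $w$. Our set has $|I'\setminus I|\le C\sigma n$, and there are
$\exp(O(n\sigma\log(1/\sigma)))$ such sets. A union bound gives the limit of the AMSE. In
other words, $\sigma^2/\tau^2\to1-\epsilon/\delta$.

Since $\hat B-B\to0$ in $L^2$, the level $\zeta$ is attained at thresholds $s\to g$. By
\eqref{eq:d}, the size of the test is at most $2\Phi(-s/\tau)$. This gives the upper bound on
the AFDP.

Now let $q\ge1$. As $\tau\to0$, $R_q(\tau)/\tau^2$ tends to $M_1(\epsilon)\le1$ if $q=1$, and to $1$
if $q>1$; see \cite{WMZ} and \cite[Appendix I]{WWM}. By \eqref{eq:opt},
$\limsup\sigma^2/\tau^2\le(1-M_1(\epsilon)/\delta)_+$. The threshold in \eqref{eq:gauss} satisfies
$z\le g+o(1)+O(\tau)$. The Gaussian tail formula gives the lower bound. \qed

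\end{document}
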